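\documentclass[a4paper,11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb,amsfonts,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PSLC}{\mathrm{PSL}(2,\mathbb{C})}
\newcommand{\SLC}{\mathrm{SL}(2,\mathbb{C})}
\newcommand{\PSLR}{\mathrm{PSL}(2,\mathbb{R})}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Mod}{\mathrm{Mod}_g}
\newcommand{\Teich}{\mathcal{T}_g}
\newcommand{\Rep}{\mathrm{Rep}_g}
\newcommand{\Area}{\mathrm{Area}}

\title[Folds and non-liftable representations]{Folded minimal surfaces and non-liftable surface group representations into $\PSLC$}
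\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a representation of a closed surface group into $\PSLC$ which does not lift to $\SLC$ never satisfies Bowditch's conditions: either some simple closed curve has translation length zero, or infinitely many pants decompositions have uniformly bounded translation lengths.
In particular, it is not simple Anosov.
We deduce that the mapping class group acts conservatively on the non-liftable component of the character variety, where it therefore has no domain of discontinuity.
The main step is to realize every representation satisfying Bowditch's conditions by an immersed surface of least area.
\end{abstract}

\maketitle

\section{Introduction}

Fix a closed, connected, oriented surface $\Sigma_g$ of genus $g\geq 2$.
Write $\Gamma_g$ for its fundamental group and $\Mod$ for its mapping class group.
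Goldman \cite{gol88} proved that $\Hom(\Gamma_g,\PSLC)$ has two connected components, made respectively of the representations that lift to $\SLC$ and of those that do not.
We denote by $\Rep^+$ and $\Rep^-$ the corresponding spaces of conjugacy classes of Zariski-dense representations, and set $\Rep:=\Rep^+\sqcup\Rep^-$.

Quasi-Fuchsian space is an open subset of $\Rep^+$ on which $\Mod$ acts properly discontinuously.
Following Bowditch \cite{bow98} and Goldman \cite{gol06}, one expects that there is no other domain of discontinuity in $\Rep$ (see the survey \cite{can15}).
In this paper we prove that there is none in $\Rep^-$.

\subsection{Domination along simple closed curves}

For a representation $\rho:\Gamma_g\to\PSLC$ and an element $\gamma\in\Gamma_g$, we set
$$\lambda_\rho(\gamma):=\inf_{x\in\HH^3} d(x,\rho(\gamma)\cdot x).$$
Gu\'eritaud--Kassel--Wolff \cite{gkw15} and Deroin--Tholozan \cite{dt16} showed that for a non-Fuchsian $\rho$ with values in $\PSLR$, the function $\lambda_\rho$ is bounded \emph{above} by $C\lambda_j$ for some Fuchsian $j$ and some $C<1$.
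The dynamics of $\Mod$ is related to the opposite kind of bound,
\begin{equation}\label{eqn:simple}
\inf_{\gamma\in\mathcal{S}}\ \frac{\lambda_\rho(\gamma)}{\lambda_j(\gamma)}>0 ,
\end{equation}
where $\mathcal{S}$ is the set of essential simple closed curves on $\Sigma_g$.
This condition does not depend on the Fuchsian representation~$j$.
It holds for the \emph{simple Anosov} representations of Tholozan--Wang \cite{tw23}, and it implies the following version of the conditions introduced in \cite{bow98} for the punctured torus.

\begin{definition}\label{def:bowditch}
A representation $\rho$ satisfies \emph{Bowditch's conditions} if
\begin{itemize}
  \item[(B1)] $\lambda_\rho(\gamma)>0$ for all $\gamma\in\mathcal{S}$;
  \item[(B2)] for every $C>0$, only finitely many pants decompositions of $\Sigma_g$ have $\lambda_\rho\leq C$ on all their cuffs.
\end{itemize}
\end{definition}

Our main result is the following.

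\begin{theorem}\label{thm:main}
A representation $\rho:\Gamma_g\to\PSLC$ that does not lift to $\SLC$ does not satisfy Bowditch's conditions.
In particular, the infimum in \eqref{eqn:simple} is zero, and $\rho$ is not simple Anosov.
\end{theorem}

No genericity or discreteness is assumed.
For representations into $\PSLR$, related questions have been studied by March\'e--Wolff \cite{mw16} in genus~$2$, and recently by Lin \cite{lin26} and Wan \cite{wan26} in higher genus.
For $\PSLC$, Souto--Storm \cite{ss06} studied the dynamics on the boundary of quasi-Fuchsian space.
We know of no earlier result excluding simple Anosov representations, or domains of discontinuity, from an entire component.
In larger groups there do exist simple Anosov representations that are not Anosov: see \cite{tw23} for $\mathrm{SL}(d,\C)$ with $d\geq 4$, and compare \cite{rem26} for $\mathrm{PU}(2,1)$.

\subsection{Surfaces of least area}

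Let $a(\rho)$ be the infimum of the areas, measured on a fundamental domain, of the $\rho$-equivariant maps $\widetilde{\Sigma}_g\to\HH^3$.
Theorem~\ref{thm:main} is a consequence of the following statement, which concerns both components.

\begin{theorem}\label{thm:immersed}
If $\rho:\Gamma_g\to\PSLC$ satisfies Bowditch's conditions, then the infimum $a(\rho)$ is attained by a $\rho$-equivariant minimal \emph{immersion}, and $a(\rho)\geq 2\pi(g-1)$.
\end{theorem}

The area bound puts a limit on how strongly such a representation can be dominated.

\begin{corollary}\label{cor:lip}
If $\rho$ satisfies Bowditch's conditions and $j$ is Fuchsian, then every $(j,\rho)$-equivariant map $\HH^2\to\HH^3$ has Lipschitz constant at least $1/\sqrt{2}$.
\end{corollary}

\subsection{Idea of the proof}

There is an analogy with \cite{gkw15}: the ``wrong'' value of a characteristic class forces a surface to be folded, and a fold yields an inequality.
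In \cite{gkw15} the class is the Euler class and the inequality compares lengths.
Here the class is the second Stiefel--Whitney class and the inequality compares areas.

Bowditch's conditions imply that least-area surfaces exist, and that their conformal structures form a compact subset $\mathcal{M}$ of Teichm\"uller space.
If $\rho$ does not lift, each of these surfaces must have a branch point.
Two arcs with the same image emanate from this point; we cut along them and reglue crosswise, which does not change the area.
If this creates a fold, then the area can be strictly decreased, which is absurd.
If it does not, then the branch point can be moved freely, and $\mathcal{M}$ contains a holomorphic disk through the given point.
By the maximum principle, this cannot happen at every point of a compact set.

Several ingredients are classical.
Minimizing energy over conformal structures goes back to Schoen--Yau \cite{sy79} and Sacks--Uhlenbeck \cite{su82}, and to Goldman--Wentworth \cite{gw07} in the equivariant setting.
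The surgery that creates the fold is due to Osserman \cite{oss70} and Gulliver \cite{gul73}; we include a proof adapted to our situation.
Moving branch points is a standard operation on branched geometric structures \cite{cdf14}.
We believe that combining it with the maximum principle is known to experts for representations into $\PSLR$, and we claim no novelty in that case.
The area bound for stable minimal immersions is due to Uhlenbeck \cite{uhl83}.

\subsection{An application to mapping class group dynamics}

The space $\Rep$ carries Goldman's holomorphic symplectic form $\Omega$ \cite{gol84}, hence a $\Mod$-invariant measure $\mu:=|\Omega^{3g-3}|^2$.
The action of $\Mod$ on an invariant Borel set is \emph{conservative} if, for every Borel subset $A$ of positive measure, there are infinitely many $\phi\in\Mod$ with $\mu(A\cap\phi A)>0$.

\begin{theorem}\label{thm:conservative}
The action of $\Mod$ on $\Rep^-$ is conservative.
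In particular, it is not properly discontinuous on any nonempty invariant open subset.
The same holds for the action on $\{[\rho]\in\Rep^+\,|\,a(\rho)<2\pi(g-1)\}$.
\end{theorem}

The last set is open.
It contains every point of $\Rep^+$ close enough to a representation that has bounded image or factors through a free group, since $a$ vanishes at those representations.

Our results fall short of the full conjectural picture in two ways.
We do not decide whether a \emph{liftable} representation satisfying Bowditch's conditions must be quasi-Fuchsian; for these we only prove Theorem~\ref{thm:immersed} and its consequences.
Also, we prove conservativity of the action on $\Rep^-$, not ergodicity.

\subsection{Organization of the paper}

Section~\ref{sec:reminders} collects background on energy, on the lifting obstruction, on folded hyperbolic structures, and on Teichm\"uller space.
Theorems \ref{thm:main} and~\ref{thm:immersed} are proved in Section~\ref{sec:immersed}, and Theorem~\ref{thm:conservative} in Section~\ref{sec:recurrence}.

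\section{Reminders and useful facts}\label{sec:reminders}

\subsection{Area and energy}\label{subsec:energy}

Let $\mathcal{F}_\rho$ be the set of locally Lipschitz, $\rho$-equivariant maps $f:\widetilde{\Sigma}_g\to\HH^3$.
The area of such a map, counted with multiplicity, is an integral over $\Sigma_g$, and we set $a(\rho):=\inf_{f\in\mathcal{F}_\rho}\Area(f)$.

View $f$ as a section of the flat $\HH^3$-bundle defined by $\rho$.
It is a limit of smooth sections, both uniformly and in $W^{1,2}$, and the areas converge.
Therefore $a(\rho)$ is also the infimum over smooth maps.
A smooth equivariant map can be deformed along with $\rho$, continuously in the $C^1$ topology, so the function $a$ is upper semicontinuous.

For a point $X$ of the Teichm\"uller space $\Teich$, represented by a complex structure on $\Sigma_g$, we set
$$E_X(f):=\frac12\int_X|df|^2\quad\text{and}\quad E_\rho(X):=\inf_{f\in\mathcal{F}_\rho}E_X(f).$$
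We have $\Area(f)\leq E_X(f)$, with equality if and only if $f$ is weakly conformal.
The function $E_\rho:\Teich\to\R$ is continuous, because a $K$-quasiconformal change of complex structure changes energies by a factor of at most~$K$.

If $\rho(\Gamma_g)$ fixes no point of $\partial_\infty\HH^3$, then the infimum $E_\rho(X)$ is attained by a harmonic map \cite{don87,cor88}.
This map is real analytic in the holomorphic charts of~$X$.

\begin{lemma}\label{lem:morrey}
We have $a(\rho)=\inf_{X\in\Teich}E_\rho(X)$.
If $E_X(f)=a(\rho)$ for some $X\in\Teich$ and $f\in\mathcal{F}_\rho$, then $f$ is weakly conformal and $\Area(f)=a(\rho)$.
\end{lemma}

\begin{proof}
Since area is bounded by energy, $a(\rho)\leq\inf E_\rho$ and the second statement holds.
Conversely, let $f\in\mathcal{F}_\rho$ be smooth, let $\sigma$ be the pullback of the hyperbolic metric by $f$, and let $\sigma_0$ be a Riemannian metric on $\Sigma_g$.
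For $\varepsilon>0$, the map $f$ is $1$-Lipschitz with respect to $\sigma+\varepsilon\sigma_0$.
Its energy for the corresponding complex structure is therefore at most the area of $\sigma+\varepsilon\sigma_0$, which tends to $\Area(f)$ as $\varepsilon\to 0$.
\end{proof}

\subsection{The lifting obstruction}

The group $\PSLC$ identifies with the bundle of oriented orthonormal frames of $\HH^3$, and $\SLC$ with its spin double cover.
For $f\in\mathcal{F}_\rho$, the bundle $f^*T\HH^3$ descends to an oriented vector bundle of rank~$3$ over $\Sigma_g$.
Its frame bundle is the flat principal $\PSLC$-bundle of $\rho$, reduced to $\mathrm{SO}(3)$.
Its second Stiefel--Whitney class is thus the obstruction to lifting $\rho$ to $\SLC$ (see \cite{gol88}).

\begin{observation}\label{obs:lift}
If $\mathcal{F}_\rho$ contains a smooth immersion, then $\rho$ lifts to $\SLC$.
\end{observation}

\begin{proof}
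The vector bundle above is then isomorphic to $T\Sigma_g\oplus\R$.
Its second Stiefel--Whitney class vanishes because $\chi(\Sigma_g)$ is even.
\end{proof}

\subsection{Folded hyperbolic structures}\label{subsec:folded}

Each of $\Rep^+$ and $\Rep^-$ is a connected complex manifold of dimension $6g-6$.
For $\Rep^+$, connectedness follows from the irreducibility of the variety $\Hom(\Gamma_g,\SLC)$ \cite{rbc96}.
For $\Rep^-$, it follows from \cite{gol88}: non-liftable representations have discrete centralizer, hence are smooth points of $\Hom(\Gamma_g,\PSLC)$ \cite{gol84}, and those that are not Zariski-dense form a proper subvariety.

Given a pants decomposition $\Pi$ of $\Sigma_g$, let $\mathcal{Y}_\Pi\subset\Rep$ be the open set of classes $[\rho]$ such that $\lambda_\rho>0$ on every cuff, and such that $\rho$ is irreducible on the fundamental group of every pair of pants.

\begin{lemma}\label{lem:generic}
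The complement of $\mathcal{Y}_\Pi$ in $\Rep$ has measure zero.
\end{lemma}

\begin{proof}
Choose a hyperbolic structure on $\Sigma_g$ such that, in one pair of pants $P$ of~$\Pi$, no cuff length is the sum of the other two.
Its holonomy lies in $\mathcal{Y}_\Pi\cap\Rep^+$.
By \cite[\S\,2.3 and \S\,3.2]{gkw15}, folding one of the two ideal triangles of a triskelion lamination of $P$ gives a representation into $\PSLR$ of Euler class $\pm(2g-3)$, with the same cuff lengths, which is still Fuchsian on the other pairs of pants.
This representation is irreducible on $\pi_1(P)$: otherwise, one cuff length of $P$ would be the sum of the other two.
Its Euler class is odd, so it lies in $\mathcal{Y}_\Pi\cap\Rep^-$.

The cuff lengths can be varied in this construction.
Hence, on each of the connected manifolds $\Rep^\pm$, the squared trace of each cuff is a nonconstant holomorphic function, and reducibility on a given pair of pants defines a proper analytic subset.
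We conclude by noting that $\lambda_\rho(\gamma)=0$ if and only if $\mathrm{tr}^2\rho(\gamma)\in[0,4]$.
\end{proof}

\subsection{Teichm\"uller space}

We write $\ell_X(\gamma)$ for the hyperbolic length of $\gamma\in\mathcal{S}$ on $X\in\Teich$.
We shall use the following standard facts (see \cite{bus92,it92}).
\begin{itemize}
  \item[(T1)] \emph{Collars.} A simple closed geodesic of length $\ell$ is the core of an embedded annulus of modulus $M(\ell)>0$, where $M$ is a decreasing function with $M(\ell)\to+\infty$ as $\ell\to 0$.
  Any closed geodesic crossing it has length bounded below by a positive decreasing function of~$\ell$.
  \item[(T2)] \emph{Bers's constant.} Every $X\in\Teich$ has a pants decomposition whose cuffs have length at most a constant $B_g$.
  \item[(T3)] \emph{Compactness.} The surfaces of systole at least $\varepsilon>0$ form a compact subset of $\Teich/\Mod$.
  The surfaces on which a given filling system of curves has length at most a given constant form a compact subset of $\Teich$.
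  \item[(T4)] \emph{Bers's embedding.} There is a holomorphic embedding $\beta:\Teich\to\C^{3g-3}$.
\end{itemize}

\section{Immersed surfaces of least area}\label{sec:immersed}

Given a representation $\rho$, we set
$$\mathcal{M}_\rho:=\{X\in\Teich\,|\,E_\rho(X)=a(\rho)\}.$$
The goal of this section is the following statement, from which Theorems \ref{thm:main} and~\ref{thm:immersed} are deduced in Section~\ref{subsec:conclusion}.

\begin{proposition}\label{prop:disk}
Suppose that $\rho(\Gamma_g)$ fixes no point of $\HH^3\cup\partial_\infty\HH^3$.
Let $X\in\mathcal{M}_\rho$, and let $f\in\mathcal{F}_\rho$ be an energy-minimizing harmonic map for~$X$.
If $f$ is not an immersion, then there is a nonconstant holomorphic map $t\mapsto X_t$ from a disk centered at $0\in\C$ to $\Teich$, with $X_0=X$ and with values in $\mathcal{M}_\rho$.
\end{proposition}

We first check that $\mathcal{M}_\rho$ is compact under Bowditch's conditions (Section~\ref{subsec:compact}).
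We then prove Proposition~\ref{prop:disk} by finding twin arcs at a branch point (Section~\ref{subsec:twins}), folding along them (Section~\ref{subsec:fold}), and moving the branch point (Section~\ref{subsec:slide}).

\subsection{Compactness}\label{subsec:compact}

\begin{lemma}\label{lem:compact}
If $\rho$ satisfies Bowditch's conditions, then $\rho(\Gamma_g)$ fixes no point of $\HH^3\cup\partial_\infty\HH^3$, and $\mathcal{M}_\rho$ is nonempty and compact.
\end{lemma}

\begin{proof}
If $\rho(\Gamma_g)$ had a fixed point in $\HH^3\cup\partial_\infty\HH^3$, then $\lambda_\rho$ would vanish on all commutators, in particular on the boundary of a one-holed torus.
This is excluded by (B1).

For the second statement it is enough, by Lemma~\ref{lem:morrey} and the continuity of $E_\rho$, to show that every sublevel set $\mathcal{K}:=\{X\,|\,E_\rho(X)\leq E_0\}$ is bounded in $\Teich$.
Let $\gamma\in\mathcal{S}$, and identify its collar in $X$ conformally with $(\R/\Z)\times(0,M)$, where $M=M(\ell_X(\gamma))$.
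Any $f\in\mathcal{F}_\rho$ maps a lift of each horizontal loop to a path of length at least $\lambda_\rho(\gamma)$.
By the Cauchy--Schwarz inequality, $E_X(f)\geq M\lambda_\rho(\gamma)^2/2$.
Therefore
\begin{equation}\label{eqn:length-area}
M(\ell_X(\gamma))\,\lambda_\rho(\gamma)^2\leq 2E_0\quad\text{for all }X\in\mathcal{K}\text{ and }\gamma\in\mathcal{S}.
\end{equation}

By \eqref{eqn:length-area} and (B2), the pants decompositions given by (T2) for the various $X\in\mathcal{K}$ belong to a finite list.
By \eqref{eqn:length-area} and (B1), the lengths of their cuffs are bounded away from $0$ on $\mathcal{K}$.
Any other simple closed geodesic of $X\in\mathcal{K}$ crosses a cuff of length at most $B_g$.
By (T1), the systole is thus bounded away from $0$ on~$\mathcal{K}$.

By the first part of (T3), there is a constant $B'$ such that every $X\in\mathcal{K}$ has two pants decompositions, with cuffs of length at most $B'$, which together fill $\Sigma_g$.
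By \eqref{eqn:length-area} and (B2) again, these belong to a finite list.
The second part of (T3) now shows that $\mathcal{K}$ is bounded.
\end{proof}

\subsection{Twin arcs at a branch point}\label{subsec:twins}

Until the end of Section~\ref{subsec:slide}, let $X$ and $f$ be as in Proposition~\ref{prop:disk}.
The map $f$ is nonconstant and real analytic.
By Lemma~\ref{lem:morrey}, it is weakly conformal and has area $a(\rho)$.
Since it is not an immersion, $df$ vanishes at some point $p\in\widetilde{\Sigma}_g$.
We work in a disk around $p$ that embeds in $\Sigma_g$, and every modification of $f$ in this disk is understood to be extended equivariantly.

Use the ball model of $\HH^3$, centered at $f(p)$, and a holomorphic coordinate $z$ centered at~$p$.
Let $m\geq 2$ be the degree of the first nonzero term in the Taylor expansion of $f$.
The harmonic map equation gives $\Delta f=O(|df|^2)$, so this term is harmonic: it has the form $\mathrm{Re}(Az^m)$ with $A\in\C^3\smallsetminus\{0\}$.
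Conformality gives $A\cdot A=0$.
Hence, after rescaling $z$, there are orthonormal coordinates $(v,y)\in\C\times\R$ on the ball such that
$$v\circ f=z^m+O(|z|^{m+1})\quad\text{and}\quad y\circ f=O(|z|^{m+1}).$$
These estimates may be differentiated.
It follows that $w:=z\,(v\circ f/z^m)^{1/m}$ is an orientation-preserving $C^1$ coordinate near $p$, which is analytic away from~$p$.
On a small closed disk $D=\{|w|\leq r_0\}$ we have
\begin{equation}\label{eqn:graph}
f(w)=(w^m,\varphi(w)).
\end{equation}
Thus, away from $w=0$, the surface is locally a graph over the $v$-plane.
These graphs have bounded slope, and they are analytic solutions of the minimal surface equation of the hyperbolic metric.

\begin{lemma}\label{lem:twins}
There exist an $m$-th root of unity $\zeta\neq 1$ and an arc $\alpha:[0,s_0]\to\mathrm{int}(D)$ with $\alpha(0)=0$ such that
\begin{itemize}
  \item $|\alpha|$ is strictly increasing;
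  \item $c:=\alpha^m$ is real analytic, and $c'(s)\neq 0$ for $s>0$;
  \item $\varphi(\zeta\alpha(s))=\varphi(\alpha(s))$ for all $s$.
\end{itemize}
\end{lemma}

\begin{proof}
The continuous function $w\mapsto\varphi(e^{2\pi i/m}w)-\varphi(w)$ has mean zero on every circle centered at $0$, so it vanishes somewhere on each of them.
Therefore the semianalytic set
$$\{(z,z')\,|\,z\neq z'\text{ and }f(z)=f(z')\}$$
has $(0,0)$ in its closure.
By the curve selection lemma (see \cite{bm88}), there is an analytic arc $s\mapsto(z(s),z'(s))$ that starts at $(0,0)$ and lies in this set for $s>0$.
Let $\alpha(s)$ and $\alpha'(s)$ be the $w$-coordinates of $z(s)$ and $z'(s)$.
For $s>0$ they are distinct and have the same $m$-th power, by \eqref{eqn:graph}.
By continuity, $\alpha'=\zeta\alpha$ for a constant root of unity $\zeta\neq 1$.
The arc $c=v\circ f\circ z$ is analytic and nonconstant, with $c(0)=0$, so the remaining properties hold if $s_0$ is small enough.
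\end{proof}

\subsection{Folding along the twin arcs}\label{subsec:fold}

\begin{lemma}\label{lem:fold}
We have $f(\zeta w)=f(w)$ for all $w\in D$.
\end{lemma}

\begin{proof}
Set $\psi(w):=\varphi(\zeta w)-\varphi(w)$.
This function is analytic on $D\smallsetminus\{0\}$ and vanishes along $\alpha$.
We claim that $d\psi$ also vanishes at $\alpha(s)$ for all $0<s<s_0$.
Suppose by contradiction that it is nonzero at some $\alpha(s_1)$.

The arcs $\alpha$ and $\alpha'=\zeta\alpha$ meet only at $0$, because $|\alpha|$ is strictly increasing.
Orient them away from $0$, and cut $D$ along their union.
This opens a hole with four sides.
Using the identification $w\leftrightarrow\zeta w$, glue the left bank of $\alpha$ to the right bank of $\alpha'$, and the left bank of $\alpha'$ to the right bank of~$\alpha$.
The hole is closed up along its other diagonal, and we obtain a disk $D'$ with the same boundary as~$D$.

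By Lemma~\ref{lem:twins}, the map $f$ induces a continuous map $f':D'\to\HH^3$.
Its $v$-component is a branched covering onto a disk.
Pulling back the Euclidean metric by this covering gives a flat metric on $D'$ with finitely many cone points, for which $f'$ is Lipschitz since the graphs have bounded slope.
Identify $D'$ with $D$ by a bi-Lipschitz homeomorphism that is the identity near the boundary.
Then $f'$, extended by $f$, is an element of $\mathcal{F}_\rho$, and
$$\Area(f')=\Area(f)=a(\rho).$$

Now consider the point $q\in D'$ on the left bank of $\alpha$ with parameter $s_1$.
Near $q$, the image of $f'$ consists of two smooth minimal graphs, lying over the two sides of the arc $c$.
The left one is part of the sheet of $f$ through $\alpha(s_1)$, and the right one is part of the sheet through $\alpha'(s_1)$.
Since $d\psi\neq 0$ at $\alpha(s_1)$, their tangent planes at $f'(q)$ are distinct.
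In other words, $f'$ is \emph{folded} along the common boundary arc $b$ of the two graphs.
Their outward unit conormals $\nu_1,\nu_2$ along $b$ satisfy $\nu_1+\nu_2\neq 0$ near $f'(q)$.

Choose a smooth vector field $V$ on $\HH^3$, supported in a very small ball around $f'(q)$, such that $\langle V,\nu_1+\nu_2\rangle\leq 0$ along $b$, with strict inequality at $f'(q)$.
Apply the flow of $V$ to the restriction of $f'$ to a neighborhood of $q$, and leave $f'$ unchanged elsewhere.
Since both graphs are minimal, the derivative of the area at time $0$ is
$$\int_b\langle V,\nu_1+\nu_2\rangle<0.$$
We obtain elements of $\mathcal{F}_\rho$ of area less than $a(\rho)$.
This contradiction proves the claim.

By the claim, the sheets through $\alpha(s)$ and $\alpha'(s)$ are graphs of two analytic solutions of the same second-order elliptic equation, with the same values and first derivatives along~$c$.
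By ellipticity, the equation then determines all their higher derivatives along $c$, so the two solutions coincide.
Thus $\psi$ vanishes on an open set.
Being analytic on the connected set $D\smallsetminus\{0\}$, it vanishes identically.
\end{proof}

\subsection{Moving the branch point}\label{subsec:slide}

\begin{proof}[Proof of Proposition~\ref{prop:disk}]
Let $n\geq 2$ be the order of $\zeta$; it divides~$m$.
By Lemma~\ref{lem:fold}, the orientation-preserving map $R:w\mapsto\zeta w$ satisfies $f\circ R=f$.
Since $f$ is a conformal immersion on $D\smallsetminus\{0\}$, the map $R$ is holomorphic for $X$ there, hence also at~$p$.
Having finite order $n$, it is a rotation in some holomorphic coordinate $u$ centered at $p$.
Therefore, for small $r>0$ we may write
$$f(u)=F(u^n)\quad\text{for }|u|\leq 2r.$$
The map $F$ is conformal away from $0$.
It is Lipschitz because $|df|=O(|u|^{m-1})$ and $m\geq n$.

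For small $t\in\C$, consider the polynomial $P_t(u):=u^n+tu^{n-2}$ and the topological disk $D_t:=\{u\,|\,|P_t(u)|<(2r)^n\}$.
There is a unique biholomorphism $h_t$, close to the identity, from the annulus $\{r<|u|<2r\}$ onto $\{r^n<|P_t|<(2r)^n\}$, such that $P_t(h_t(u))=u^n$.
It depends holomorphically on $t$, and
\begin{equation}\label{eqn:schiffer}
h_t(u)=u-\frac{t}{nu}+O(t^2).
\end{equation}
Let $X_t$ be the Riemann surface obtained by gluing $D_t$ to $X\smallsetminus\{|u|\leq r\}$ by means of~$h_t$.
It inherits a marking from $X$, since only a disk has been changed.
The map $t\mapsto X_t\in\Teich$ is holomorphic, and $X_0=X$.

Define $f_t$ to be $F\circ P_t$ on $D_t$ and $f$ elsewhere.
The two definitions agree on the gluing annulus, so $f_t\in\mathcal{F}_\rho$.
The map $f_t$ is weakly conformal for $X_t$.
It has the same area as $f$, because $P_t$ and $P_0$ both cover the disk of radius $(2r)^n$ exactly $n$ times.
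Hence $E_{X_t}(f_t)=a(\rho)$, and $X_t\in\mathcal{M}_\rho$ by Lemma~\ref{lem:morrey}.

It remains to see that the family is nonconstant.
By \eqref{eqn:schiffer}, its Kodaira--Spencer class at $t=0$ is represented, up to sign, by the vector field $\frac{1}{nu}\frac{\partial}{\partial u}$ on the gluing annulus.
The pairing of this class with a holomorphic quadratic differential $Q(u)\,du^2$ on $X$ is a nonzero constant times the residue of $Q(u)/u$, which is $Q(0)$.
In genus $g\geq 2$, the holomorphic quadratic differentials have no common zero.
The derivative of $t\mapsto X_t$ at $0$ is therefore nonzero.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:main} and~\ref{thm:immersed}}\label{subsec:conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:immersed}]
By Lemma~\ref{lem:compact}, the set $\mathcal{M}_\rho$ is nonempty and compact.
Choose $X\in\mathcal{M}_\rho$ maximizing $\|\beta(X)\|$, where $\beta$ is the embedding (T4) and $\|\cdot\|$ is the Euclidean norm.
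Let $f$ be an energy-minimizing harmonic map for $X$; it has area $a(\rho)$ by Lemma~\ref{lem:morrey}.

If $f$ were not an immersion, Proposition~\ref{prop:disk} would give a nonconstant holomorphic map $t\mapsto\beta(X_t)$ whose norm is maximal at $t=0$.
This is impossible by the maximum principle.
Hence $f$ is a minimal immersion.

Let $I\!I$ be its second fundamental form.
Pushing $f$ along its unit normal at unit speed is an equivariant variation.
Since $f$ has least area, the second variation of area is nonnegative:
$$\int_{\Sigma_g}\big(2-|I\!I|^2\big)\geq 0.$$
The induced metric has curvature $-1-|I\!I|^2/2$, so the Gauss--Bonnet formula gives
$$4\pi(g-1)=a(\rho)+\frac12\int_{\Sigma_g}|I\!I|^2\leq 2\,a(\rho).\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $\rho$ satisfies Bowditch's conditions, then it lifts to $\SLC$ by Theorem~\ref{thm:immersed} and Observation~\ref{obs:lift}.
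Condition \eqref{eqn:simple} implies Bowditch's conditions, because only finitely many curves have $\lambda_j$ below any given bound.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lip}]
A $C$-Lipschitz, $(j,\rho)$-equivariant map has area at most $4\pi(g-1)\,C^2$.
By Theorem~\ref{thm:immersed}, this number is at least $2\pi(g-1)$.
\end{proof}

\section{Conservativity of the action}\label{sec:recurrence}

In this section we deduce Theorem~\ref{thm:conservative} from the previous results.
We first bound a volume in complex Fenchel--Nielsen coordinates (Section~\ref{subsec:volume}).
We then sum over pants decompositions (Section~\ref{subsec:unfold}), as in Mirzakhani's integration method \cite{mir07}.

\subsection{Representations with short cuffs}\label{subsec:volume}

Let $\Pi$ be a pants decomposition with cuffs $\gamma_1,\dots,\gamma_N$, where $N=3g-3$.
Let $\mathrm{Tw}_\Pi\subset\Mod$ be the group generated by the Dehn twists along the cuffs.
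For $C>0$, we set
$$\mathcal{B}_\Pi(C):=\{[\rho]\in\mathcal{Y}_\Pi\,|\,\lambda_\rho(\gamma_i)\leq C\text{ for all }i\}.$$

\begin{lemma}\label{lem:volume}
There is a Borel set $\mathcal{D}$ of finite measure whose translates under $\mathrm{Tw}_\Pi$ cover $\mathcal{B}_\Pi(C)$.
\end{lemma}

\begin{proof}
On $\mathcal{Y}_\Pi$, each $\rho(\gamma_i)$ has a complex translation length $L_i\in\C/2\pi i\Z$, with real part $\lambda_\rho(\gamma_i)>0$.
Its centralizer consists of the elements with the same axis and the same endpoints, which are parametrized by their complex translation length $t_i\in\C/2\pi i\Z$.
Twisting along the cuffs by these elements defines a holomorphic action of $(\C/2\pi i\Z)^N$ on $\mathcal{Y}_\Pi$.
This action preserves $L=(L_1,\dots,L_N)$, and it is free because the image of each pants group has trivial centralizer.
The Dehn twist along $\gamma_i$ acts as the twist with parameter $t_i=\pm L_i$.

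An irreducible representation of a pants group into $\SLC$ is determined up to conjugacy by its three boundary traces.
Therefore, at most two conjugacy classes of irreducible representations into $\PSLC$ have three given complex lengths.
Once these classes are fixed for all the pairs of pants, $[\rho]$ is determined up to twisting.
Thus each fiber of $L$ is a union of at most $2^{2g-2}$ orbits.

By \cite{gol86}, the Hamiltonian vector field of $L_i$ is a constant multiple of $\partial/\partial t_i$.
It follows that $L$ is a submersion, and that in the coordinates $(L,t)$ given by any local holomorphic section of $L$, the form $\Omega^N$ is a constant multiple of $\bigwedge_i dL_i\wedge dt_i$.
Hence $\mu$ is a constant multiple of Lebesgue measure in these coordinates.

Choose a Borel set that meets each orbit in $\mathcal{B}_\Pi(C)$ exactly once and is contained in countably many such sections.
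Let $\mathcal{D}$ be obtained from it by applying all twists with $0\leq\mathrm{Re}\,t_i<\mathrm{Re}\,L_i$.
The translates of $\mathcal{D}$ under $\mathrm{Tw}_\Pi$ cover $\mathcal{B}_\Pi(C)$.
Up to a constant factor, $\mu(\mathcal{D})$ is at most
$$2^{2g-2}\Big(\int_0^C(2\pi)^2\,x\,dx\Big)^N<+\infty.\qedhere$$
\end{proof}

\subsection{Proof of Theorem~\ref{thm:conservative}}\label{subsec:unfold}

Let $A\subset\Rep$ be a Borel set of positive measure, and suppose that $\mu(A\cap\phi A)>0$ for only a finite number $K$ of elements $\phi\in\Mod$.
We shall prove that almost every point of $A$ satisfies Bowditch's conditions.

Every curve of $\mathcal{S}$ is a cuff of some pants decomposition, and there are countably many pants decompositions.
By Lemma~\ref{lem:generic}, almost every point of $\Rep$ lies in all the sets $\mathcal{Y}_\Pi$, and in particular satisfies (B1).

The union of the null sets among the $A\cap\phi A$, together with their translates, is an invariant null set.
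Outside it, we have
$$\sum_{\phi\in\Mod}\mathbf{1}_A(\phi\cdot[\rho])\leq K.$$
Fix $\Pi$ and $C$, and let $\mathcal{D}$ be given by Lemma~\ref{lem:volume}.
The set $\mathcal{B}_{\phi\Pi}(C)=\phi\,\mathcal{B}_\Pi(C)$ is covered by the translates of $\mathcal{D}$ under the coset $\phi\,\mathrm{Tw}_\Pi$.
Distinct decompositions $\phi\Pi$ give disjoint cosets.
By invariance of $\mu$,
\begin{align*}
\sum_{\Pi'\in\Mod\cdot\Pi}\mu\big(A\cap\mathcal{B}_{\Pi'}(C)\big)
&\leq\sum_{\phi\in\Mod}\mu(A\cap\phi\mathcal{D})\\
&=\int_{\mathcal{D}}\ \sum_{\phi\in\Mod}\mathbf{1}_A(\phi\cdot[\rho])\,d\mu
\ \leq\ K\mu(\mathcal{D})<+\infty.
\end{align*}
There are only finitely many $\Mod$-orbits of pants decompositions.
By the Borel--Cantelli lemma, almost every point of $A$ therefore belongs to only finitely many of the sets $\mathcal{B}_{\Pi'}(C)$.
Letting $C$ range over the positive integers, we see that almost every point of $A$ satisfies (B2).

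By Theorems \ref{thm:main} and~\ref{thm:immersed}, almost every point $[\rho]$ of $A$ lies in $\Rep^+$ and satisfies $a(\rho)\geq 2\pi(g-1)$.
Hence $A$ cannot be contained in either of the two invariant sets of Theorem~\ref{thm:conservative}, and the action on each of them is conservative.

Finally, if $\Mod$ acted properly discontinuously on a nonempty invariant open subset of one of these sets, then any relatively compact, nonempty open subset $A$ of it would have positive measure and meet only finitely many of its translates.
This would contradict conservativity.
\qed

\end{document}
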